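\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{hyp}{Property}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}

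\title[Nearby cycles and $p$-adic étale cohomology]{Comparison between
$\ell$-adic nearby cycles and $p$-adic étale cohomology, with an
application to Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a $p$-adic field, and let
$\cX$ be any projective integral model, however singular. We prove that
every inertial type of the $p$-adic étale cohomology of $X$, in any
degree, occurs in the $\ell$-adic nearby cycles of $\cX$. The cohomology
is therefore semistable when the nearby cycles are unipotent. We also
prove that it is crystalline when there are no vanishing cycles. For
Shimura varieties of abelian type with parahoric level at an odd prime
$p$, the method reaches torsion classes: in every degree and every
weight, the cohomology modulo $p^n$ is a quotient of two lattices in a
semistable representation with Hodge--Tate weights in the expected
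interval.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cX$ be a projective scheme over the ring of integers of a finite
extension $K$ of $\Q_p$, with smooth generic fibre $X$. Nothing is
assumed about the special fibre. The inertia group of $K$ acts on the
$\ell$-adic nearby cycles of $\cX$ for $\ell\ne p$, and these can be
computed locally. It also acts on Fontaine's modules
$D_{\mathrm{pst}}(H^i(X_{\overline K},\Q_p))$. We show that every
irreducible constituent of the second action occurs in the first
(Theorem \ref{types}). In particular, \emph{if inertia acts unipotently
on the $\ell$-adic nearby cycles, then all the $H^i(X_{\overline
K},\Q_p)$ are semistable}. We also show that \emph{if $\cX$ has no
$\ell$-adic vanishing cycles, then they are crystalline}, with the
characteristic polynomials of Frobenius of the special fibre (Theorem
\ref{cris}). When the singularities are described by a local model, we
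can treat torsion coefficients as well (Theorem \ref{torsion}). This
applies to Shimura varieties of abelian type with parahoric level at
$p>2$, compact or not, with no bound on the degree or the weight
(Theorem \ref{shimura}). Results about quotients of semistable lattices,
such as the ramification bounds of \cite{CL}, thus apply to all their
torsion classes.

\bigskip

The comparison theorems of Faltings \cite{Fal} and Tsuji \cite{Tsu} give
crystallinity and semistability for smooth and for semistable models. For
a general model, alterations give semistability only over an uncontrolled
extension of $K$. Our criterion is predicted by Fontaine's conjecture
\cite{Fon} that the Weil--Deligne representation of each $H^i$ is
independent of $\ell$, the prime $\ell=p$ included. That conjecture is
open. Ochiai \cite{Och} proved the independence of the alternating sum of
traces, which leaves room for cancellation between degrees.

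For Shimura varieties with good reduction, Rozensztajn \cite{Roz} compared
étale and crystalline cohomology with automorphic coefficients by means
of powers of the universal abelian scheme. In the unitary case her
theorem includes torsion, when the degree and the weight are small
relative to $p$; see also Lan and Suh \cite{LSuh}. Emerton and Gee
\cite{EG} studied mod $p$ cohomology in the presence of semistable
models. At parahoric level the natural models are seldom semistable
\cite{HPR}, and semistable modifications have been constructed case by
case (see \cite{YZZ}). The unipotence of their $\ell$-adic nearby cycles,
on the other hand, is well established \cite{HN,PZ,Lev}. We carry it over
to the $p$-adic side.

\bigskip

Our method is to apply Ochiai's theorem where no cancellation can occur.
A construction of Beilinson \cite{Bei87} (see also Nori \cite{Nor}) uses
hyperplane sections to produce a complex of Galois modules computing the
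cohomology of $X$. Each term is built from pairs of varieties having
cohomology in a single degree. It thus has the same inertial types for
$\ell$ and for $p$. The terms are also torsion-free, which gives access
to torsion classes. Part \ref{objects} describes the geometric setting,
Part \ref{representations} recalls Ochiai's theorem, and Part
\ref{sheaves} constructs the complex.

The main difficulty is that nearby cycles do not commute with restriction
to a hyperplane, even one with generic reduction. For a uniformizer $\pi$,
the curve $t^p=\pi^px$ is universally homeomorphic to the affine line
through $x=s^p$, $t=\pi s$, so it has no vanishing cycles. Its section
$x=a$ has generic fibre $s^p=a$, and this is wildly ramified for some $a$
in every residue class. In Part \ref{sections} we show that a given type
which is absent from the nearby cycles can nevertheless be kept out of
well chosen linear sections. The proof is modelled on Borger's generic
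residual perfection \cite{Bor}. With a local model, all absent types can
be avoided at once.

The theorems are stated and proved in Part \ref{comparison}.

\section{The objects under study}\label{objects}

\subsection{Notation}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\cO$,
uniformizer $\pi$ and residue field $k$. Write $\Gamma=\Gal(\overline
K/K)$, $I$ for the inertia group, and $K^\nr$, $\cO^\nr$, $\bar k$ for the
maximal unramified extension, its integers and its residue field. Fix a
prime $\ell\neq p$. The letter $\lambda$ stands for $\ell$ or $p$. We
identify $\overline K$ and $\overline\Q_\ell$ with $\mathbb C$. The
cohomology of a $K$-variety always means its étale cohomology over
$\overline K$. We write $\Psi$ for the derived nearby cycles functor.

\subsection{The geometric situation}\label{situation}

Let $\cX$ be a closed subscheme of a projective space $\PP$ over $\cO$,
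with generic fibre $X$. Let $U\subset X$ be a dense open subscheme, smooth
of pure dimension $d$, such that $j:U\to X$ is affine. Let $U'\to U$ be a
finite étale cover, $A$ an abelian scheme over $U'$, and $f:A\to U$ the
composite. Put
\[
\HH_\lambda=\bigoplus_n R^nf_*\Q_\lambda .
\]
The basic case is $A=U'=U=X$, where $\HH_\lambda=\Q_\lambda$.

Borrowing a term from \cite{Roz}, we call a lisse $\Q_p$-sheaf on $U$
\emph{attainable} if it is a subquotient of $W\otimes\HH_p$ for some
semistable representation $W$ of $\Gamma$. Such a sheaf is de Rham. Its
dual is attainable, by Poincaré duality for $f$.

\subsection{Local models and compactifications}

The next three properties are used only for torsion coefficients. They
concern an open subscheme $\cU\subset\cX$ with generic fibre $U$.

\begin{hyp}\label{h1}
There is a flat $\cO$-scheme $M$ of finite type with an action of a smooth
group scheme $\cG$, such that $M_{\bar k}$ has finitely many orbits and
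$\cG_{\bar k}$ maps smoothly onto each of them. There are a $\cG$-torsor
$\widetilde\cU\to\cU$ and a smooth equivariant morphism
$\widetilde\cU\to M$.
\end{hyp}

\begin{hyp}\label{h2}
Locally for the étale topology, $\cX$ is étale over $\overline T\times\cC$
and $\cU$ is the inverse image of $T\times\cC$. Here $T\subset\overline T$
is a normal affine embedding of a split torus, and $\cC$ is of finite type
over $\cO$.
\end{hyp}

\begin{hyp}\label{h3}
The group $I$ acts unipotently on the stalks of the nearby cycles
$\Psi\Q_\ell$ of $M$.
\end{hyp}

\subsection{Shimura varieties with parahoric level}\label{data}

In this paragraph $p>2$. Let $(G,\mathsf X)$ be a Shimura datum of abelian
type with reflex field $E$, and let $v\mid p$ be a place of $E$. Let
$\mathsf K=\mathsf K_p\mathsf K^p$, with $\mathsf K_p$ parahoric and
$\mathsf K^p$ sufficiently small. We take for $K$ a finite extension of
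$E_v$ such that \emph{$G^\ad$ splits over $K^\nr$}. If $G^\ad$ splits over
an unramified extension of $\Q_p$, as in the Siegel case, we can take
$K=E_v$.

The geometric components of $\Sh_{\mathsf K}$ are defined over $K^\nr$
\cite[\S4.3]{KP}. After a finite unramified extension of $K$, let $U$ be
the neutral component. Let $\cU$ be the corresponding component of the
integral model of Kisin, Pappas and Zhou, base changed to $\cO$.

Property \ref{h1} is \cite[Theorem 1.1.2]{KPZ}. There $M$ is the local
model, a projective scheme whose generic fibre is a flag variety. The
orbits in its special fibre are Schubert cells of an affine flag variety,
and their stabilizers are smooth.

For $\cX$ we take the closure of $\cU$ in the toroidal compactification
attached to a suitable projective cone decomposition. It is constructed by
Madapusi \cite{Mad} in the Hodge case and by Wu \cite[Theorem A]{Wu} in
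general. Property \ref{h2} is the étale local form of their description of
the boundary; see \cite[\S2]{LS}. It implies that $j$ is affine.

Property \ref{h3} is due to Pappas and Zhu \cite{PZ} and to Levin
\cite{Lev}. We recall an argument, in the manner of \cite{HR}, which shows
the role of our hypothesis on $K$. Work over $\cO^\nr$, and let $\mathbb
G_m$ act on $M$ through a generic cocharacter of a maximal split torus of
the parahoric group scheme over $\Z_p^\nr$. Both fibres have finitely many
fixed points, and every orbit of the special fibre contains one. The fixed
points of the generic fibre form a Weyl group orbit, and they are rational
over $K^\nr$ by hypothesis. Hyperbolic localization commutes with $\Psi$
\cite{Ric}, so $I$ acts unipotently on the hyperbolic localization of
$\Psi\Q_\ell$. Suppose that the non-unipotent summand of $\Psi\Q_\ell$ were
nonzero. Being equivariant, it would be lisse and nonzero along an orbit
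open in its support. Its hyperbolic localization at a fixed point of that
orbit would be a shifted twist of its stalk, hence nonzero. This is a
contradiction.

\section{Representations of $\Gamma$}\label{representations}

\subsection{Types}

Let $V$ be an $\ell$-adic representation of $\Gamma$, or a $p$-adic de Rham
representation. In the second case $V$ is potentially semistable
\cite{Ber}. In both cases it has a Weil--Deligne representation $\WD(V)$
\cite{Fon}, which we view over $\mathbb C$. The functor $\WD$ is exact and
commutes with tensor products.

A \emph{type} is an irreducible representation $\tau$ of $I$ with open
kernel. It \emph{occurs} in $V$ if it is a constituent of $\WD(V)|_I$. For
$\ell$-adic $V$ this means that $(V\otimes\tau^\vee)^I\neq0$. A de Rham
representation is semistable if and only if no nontrivial type occurs in
it. It is crystalline if and only if, moreover, the monodromy operator $N$
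vanishes.

A type occurs in a complex of nearby cycles if it occurs in the cohomology
of some stalk at a closed point. The cohomology sheaves of such a complex
split as direct sums according to types. Hence a type which does not occur
in the complex does not occur in its inverse or direct images.

We give $\Q_p(-1)$ the Hodge--Tate weight $1$. A finite $\Gamma$-module is
\emph{torsion semistable with weights in $[r,s]$} if it is the quotient of
two stable lattices in a semistable representation with Hodge--Tate
weights in $[r,s]$. This class is stable under subquotients and finite
direct sums. Pontryagin duality changes $[r,s]$ into $[-s,-r]$.

All these notions can be tested after a finite unramified extension of
$K$. For the last one, embed the module in the induction of its
restriction. We shall make such extensions without further comment.

\subsection{Euler characteristics}

\begin{theo}[Ochiai {\cite[Theorems B and D]{Och}}]\label{ochiai}
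Let $Y$ be smooth and proper over $K$. The class of
$\sum_i(-1)^i\WD(H^i(Y,\Q_\lambda))$ in the Grothendieck group of
representations of the Weil group is the same for $\lambda=\ell$ and
$\lambda=p$.
\end{theo}

The $p$-adic cohomology of any $K$-variety is de Rham \cite{Bei12}. So is
the relative cohomology $H^i(Y,Y';\Q_p)$ for $Y'$ closed in $Y$, since it
is a summand of the cohomology of two copies of $Y$ glued along $Y'$. This
includes cohomology with compact support. By resolution of singularities,
smooth proper varieties generate the Grothendieck group of $K$-varieties.
Theorem \ref{ochiai} therefore holds for the compactly supported
cohomology of every $K$-variety.

\begin{lemm}\label{euler}
Let $Y$ be a closed subscheme of $U$. The $H^i_c(Y,\HH_p)$ are de Rham, and
the class of $\sum_i(-1)^i\WD(H^i_c(Y,\HH_\lambda))$ is the same for
$\lambda=\ell$ and $\lambda=p$.
\end{lemm}

\begin{proof}
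Multiplication by $2$ on $A$ acts on $R^nf_*\Q_\lambda$ by $2^n$, so it
splits the Leray spectral sequence of $f$. Thus $H^i_c(Y,R^nf_*\Q_p)$ is a
summand of $H^{i+n}_c(A_Y,\Q_p)$, and is de Rham. Let $e_+$ and $e_-$ be
the contributions of the even and the odd $n$ to the class in the
statement. The Euler characteristic of $A_Y$ is $e_+-e_-$, and that of
$A_Y/\{\pm1\}$ is $e_+$. Both are independent of $\lambda$, hence so is
$e_++e_-$.
\end{proof}

\section{The sheaves}\label{sheaves}

\subsection{Resolution by hyperplane sections}

We use perverse sheaves for the middle perversity, with coefficients in
$\Z_\lambda$ or $\Q_\lambda$. For an affine open immersion $u$, the
functors $u_!$ and $Ru_*$ are $t$-exact. On an affine variety, a perverse
sheaf has cohomology in degrees $\leq0$ and compactly supported cohomology
in degrees $\geq0$. See \cite[4.1]{BBD}; for $\Z_\lambda$ one reduces to
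$\mathbb F_\lambda$ by treating torsion and torsion-free objects
separately. In particular $\Lambda\mapsto j_!\Lambda[d]$ is an exact
functor from lisse sheaves on $U$ to perverse sheaves on $X$.

Fix an algebraic Whitney stratification of $\PP_{\mathbb C}$ for which $X$
and $U$ are unions of strata. We choose it so that the perverse sheaves
$F$ considered below are constructible for it. Let $B$ be the affine space
over $\cO$ parametrizing families of $2d+2$ linear forms on $\PP$. A point
$\beta\in B(K)$ defines hyperplanes
\[
L_1,\dots,L_{d+1},\qquad L'_1,\dots,L'_{d+1}.
\]
For a subset $J$ of the family, let $Z_J$ be the intersection of its
members, with $Z_\emptyset=\PP_K$. We call $\beta$ \emph{general} if every
$Z_J$ is empty or has codimension $|J|$, and is transversal to all strata.
By Bertini's theorem this holds on a dense open subset of $B_{\mathbb C}$.

Fix a general $\beta$. For $0\leq a,b\leq d$, put
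$Z_{a,b}=L_1\cap\dots\cap L_a\cap L'_1\cap\dots\cap L'_b$. Let $u_a$ and
$u'_b$ be the inclusions of the complements of $L_{a+1}$ and $L'_{b+1}$ in
$\PP_K$. For $F$ perverse on $X$, set
\[
Q^{a,b}(F)=Ru_{a*}u_a^*\,u'_{b!}u'^*_b\,(F|_{Z_{a,b}})(-a)[-a-b],
\qquad
C^{a,b}(F)=H^0(\PP_K,Q^{a,b}(F)).
\]
The following is a form of Beilinson's construction \cite{Bei87}.

\begin{prop}\label{cells}
\begin{enumerate}
\item The functors $C^{a,b}$ are exact.
\item The $\Gamma$-modules $C^n(F)=\bigoplus_{a-b=n}C^{a,b}(F)$ form a
complex, functorial in $F$, whose cohomology is $H^n(X,F)$.
\item Suppose that the coefficients are $\Q_\lambda$. Write $Z=Z_{a,b}$,
$L=L_{a+1}$, $L'=L'_{b+1}$ and $\chi(Y)=\sum_i(-1)^i[H^i(Y,F)]$. In the
Grothendieck group of $\lambda$-adic representations of $\Gamma$,
\[
(-1)^{a+b}[C^{a,b}(F)(a)]
=\chi(Z)-\chi(Z\cap L')-\chi(Z\cap L)(-1)+\chi(Z\cap L\cap L')(-1).
\]
\end{enumerate}
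\end{prop}

\begin{proof}
Let $i$ be the inclusion of a hyperplane transversal to a Whitney
stratification, and $u$ that of its complement. On complexes constructible
for this stratification, the purity map $i^*(-1)[-2]\to i^!$ is an
isomorphism and $i^*[-1]$ is $t$-exact; this can be checked over $\mathbb
C$. For $P$ perverse we get functorial exact sequences
\begin{gather}
0\to i_*i^*P[-1]\to u_!u^*P\to P\to0,\label{left}\\
0\to P\to Ru_*u^*P\to i_*i^*P(-1)[-1]\to0.\label{right}
\end{gather}
Each hyperplane of $\beta$ is transversal to our stratification refined by
the other hyperplanes, so these facts apply at each step below.

Splicing the sequences \eqref{left} for $L'_1,L'_2,\dots$ gives a left
resolution of $F$. Splicing the sequences \eqref{right} for
$L_1,L_2,\dots$ gives a functorial right resolution of each of its terms.
Both stop, because any $d+1$ of the hyperplanes miss $X$. We obtain a
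double complex of perverse sheaves $Q^{a,b}(F)$, exact in $F$, whose total
complex is isomorphic to $F$ in the derived category.

The cohomology of $Q=Q^{a,b}(F)$ is that of its restriction to the affine
variety $\PP_K\setminus L$, so it lies in degrees $\leq0$. By
\eqref{right}, $Q$ is an extension of two complexes with zero stalks along
$L'$. Its cohomology is therefore also the compactly supported cohomology
of $\PP_K\setminus L'$, and lies in degrees $\geq0$. So $Q$ has cohomology
only in degree $0$. This proves (1), and (2) follows from the spectral
sequence of the resolution. Assertion (3) is read from \eqref{left} and
\eqref{right}.
\end{proof}

\begin{lemm}\label{derham}
The representations $C^{a,b}(j_!\HH_p[d])$ are de Rham.
\end{lemm}

\begin{proof}
Extend $f$ to a proper morphism $\bar f:\overline A\to X$ with $\bar
f^{-1}(U)=A$. In the notation of Proposition \ref{cells}, let $Y$ be the
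inverse image of $Z\setminus L$. Let $Y'\subset Y$ be the inverse image of
$L'\cup(X\setminus U)$. The Leray spectral sequence splits as in Lemma
\ref{euler}. It exhibits $C^{a,b}(j_!R^nf_*\Q_p[d])$ as a summand of
$H^{d-a-b+n}(Y,Y';\Q_p)(-a)$.
\end{proof}

\subsection{Automorphic local systems}

We return to the situation of paragraph \ref{data}. As usual, $G^c$ is the
quotient of $G$ by the smallest central torus such that the centre of the
quotient has the same split rank over $\Q$ and over $\mathbb R$. An
algebraic representation $V$ of $G^c$ over $\Q_p$ gives a local system
$\FF(V)$ on $\Sh_{\mathsf K}$. We use the same notation for $\mathsf
K_p$-stable lattices in $V$ and their quotients.

\begin{lemm}\label{automorphic}
Given $V$, one can choose $U'$ and $A$ so that $\FF(V)|_U$ is attainable
and $\HH_\ell$ extends to a lisse sheaf on $\cU$.
\end{lemm}

\begin{proof}
The construction of $\cU$ in \cite[\S4.6]{KP} and \cite[\S7]{KPZ} starts
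from a datum $(G_1,\mathsf X_1)$ of Hodge type. It comes with a central
isogeny $G_1^\der\to G^\der$ identifying the adjoint data, and $v$ splits
completely in the compositum of the two reflex fields. We use a fibre
product, as Lovering does in \cite{Lov}. Let $G_2$ be the identity
component of $G\times_{G^\ad}G_1$, with its natural Shimura datum and the
parahoric subgroup corresponding to $\mathsf K_p$. Then
$G_2^\der=G_1^\der$.

Let $U'$ be the neutral component for $G_2$, at a small level away from
$p$. Over $\cO^\nr$, the integral models of $U'$ and $U$ are by
construction quotients of a neutral component of the integral model for
$G_1$, by finite groups acting freely. So $U'\to U$ extends to a finite
étale cover of $\cU$. Let $A$ be a power of the abelian scheme on $U'$
coming from $G_2\to G_1$. Its $\ell$-adic Tate module is trivialized by
the prime-to-$p$ Hecke tower, which is étale on integral models. Hence
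$\HH_\ell$ extends to $\cU$.

Let $V_1$ be the representation of $G_1$ giving the $H^1$ of the universal
abelian scheme. It is faithful and self-dual on $G_2^\der$. Over a finite
extension of $\Q_p$, each irreducible constituent of $V|_{G_2}$ is
therefore a summand of $\psi\otimes V_1^{\otimes n}$, for some $n$ and some
character $\psi$ of the torus $D=(G_2^c)^{\mathrm{ab}}$.

The sheaf $\FF(\psi)$ comes from the Shimura variety of $D$. By the
reciprocity law, $I$ acts on the tower for $D$ through the restriction to
$\cO^\times$ of an algebraic homomorphism
$\operatorname{Res}_{K/\Q_p}\mathbb G_m\to D_{\Q_p}$. This restriction
takes values in the parahoric subgroup of $D(\Q_p)$. Thus $\FF(\psi)|_{U'}$
is the inverse image of a character of $\Gamma$ which is algebraic on
$\cO^\times$, and such a character is crystalline.

If the power defining $A$ is large, the sheaves $\FF(V_1^{\otimes n})$ that
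we need are summands of the relative cohomology of $A/U'$. Finally,
$\FF(V)|_U$ is a summand of the direct image of $\FF(V)|_{U'}$.
\end{proof}

\section{Structures on the cohomology of linear sections}\label{sections}

\subsection{The case of an arbitrary model}

\subsubsection{The generic linear section}

Let $\bar\eta$ be a geometric generic point of $B_k$. Let $R$ be the strict
henselization of $B$ at $\bar\eta$, and $\Omega$ its fraction field. Put
$\widetilde I=\Gal(\overline\Omega/\Omega)$. The ring $R$ is a discrete
valuation ring with uniformizer $\pi$. So $\widetilde I\to I$ is
surjective and is an isomorphism on tame quotients. Its kernel $\Pi$ is a
pro-$p$ group. It is nontrivial because the residue field of $R$ is
imperfect, and this accounts for the example of the introduction.

For a subset $J$ as above, let $\cZ_J\subset\PP\times B$ be the incidence
scheme. It is a vector bundle over $\PP$, and $h:\cZ_J\to B$ is
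projective. Let $F$ be a constructible $\Q_\ell$-complex on $X$. We omit
inverse images to $\cZ_J$ from the notation, and put $\cR^i_J=R^ih_*F$.
This is a sheaf on $B_K$, with stalk $H^i(Z_J,F)$ at $\beta$.

\begin{lemm}\label{gauss}
There is a Galois equivariant isomorphism
$(\cR^i_{J,\overline\Omega})^{\Pi}\simeq(R^ih_*\Psi F)_{\bar\eta}$.
\end{lemm}

\begin{proof}
Nearby cycles commute with smooth inverse image and proper direct image.
Hence $Rh_*\Psi F=\Psi Rh_*F$. The stalk of the latter at $\bar\eta$ is the
cohomology of $Rh_*F$ over $R\otimes_{\cO^\nr}\overline K$. This ring is a
field with absolute Galois group $\Pi$. Taking $\Pi$-invariants is exact,
as $\ell\neq p$.
\end{proof}

\subsubsection{Specialization}

The next lemma is an analogue, for inertia groups, of Hilbert's
irreducibility theorem. The tower used in its proof is a concrete version
of the generic residual perfection of \cite{Bor}.

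\begin{lemm}\label{hilbert}
Let $B^\circ\subset B_{K^\nr}$ and $B'\subset B_{\bar k}$ be dense open
subsets. Consider a torsor over $B^\circ$ under a finite group $\Delta$,
and let $\Delta_0\subset\Delta$ be the image of $\widetilde I$. There is a
Zariski dense set of points $\beta\in B(\cO^\nr)\cap B^\circ(K^\nr)$, with
reduction in $B'$, at which the image of $I$ in $\Delta$ is conjugate to
$\Delta_0$.
\end{lemm}

\begin{proof}
We work over $\cO^\nr$. For any affine space $S$, define $R(S)$ and
$\Omega(S)$ as we did for $B$.

Let $x$ be a coordinate on $S$. Let $S'\to S$ be the affine space obtained
by replacing $x$ with two coordinates $y,z$, where
\[
x=y^p+\pi z .
\]
This map is dominant on special fibres, so it induces $R(S)\to R(S')$. We
claim that for every finite extension $L$ of $\Omega(S)$, the ring
$L\otimes_{\Omega(S)}\Omega(S')$ is a field.

Let $\kappa$ be the residue field of $R(S)$. It is separably closed, and
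$x$ is not a $p$-th power in it. Let $R'$ be the localization of
$R(S)[y,z]/(y^p+\pi z-x)$ at $(\pi)$. This is a discrete valuation ring
with fraction field $\Omega(S)(y)$, residue field $\kappa(x^{1/p})(z)$ and
strict henselization $R(S')$. To prove the claim we may enlarge $L$, so
that it contains $\xi$ and $\varpi$ with $\xi^p=x$ and $\varpi^p=\pi$. Put
$w=(y-\xi)/\varpi$. Then $L(y)=L(w)$, and
\[
w^p+\sum_{0<i<p}\binom pi\frac{\xi^{p-i}\varpi^i}{\pi}\,w^i+z=0 .
\]
The coefficients in the sum lie in the maximal ideal of the integers of
$L$. So for any valuation of $L(y)$ above that of $R'$, the element $w$ is
integral and its residue satisfies $\bar w^p=-\bar z$. Thus $\bar w$ is
transcendental over the residue field $\kappa_L$ of $L$, and the valuation
is the Gauss valuation of $L(w)$. In particular it is unique. Its residue
field $\kappa_L(\bar w)$ is purely inseparable over that of $R'$. The
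integral closure of $R'$ in $L(y)$ therefore stays local after strict
henselization of $R'$. As it also stays normal, the claim follows.

Now put $S_0=B$, and obtain $S_{n+1}\to S_n$ by making this substitution
in each coordinate in turn. The union $R_\infty$ of the $R(S_n)$ is a
henselian discrete valuation ring with uniformizer $\pi$. Its residue field
is separably closed and perfect. Let $L/\Omega$ be the extension with group
$\Delta_0$ defined by the torsor. By the claim, $L$ stays a field over the
fraction field of $R_\infty$. There it is totally ramified, hence defined
by an Eisenstein polynomial. The same is then true over $\Omega(S_n)$ for
some $n$.

Spread this out to a connected affine scheme $S$, étale over $S_n$, whose
special fibre is nonempty and maps into $B'$. We get a monic polynomial
$q$ over $S$, with lower coefficients divisible by $\pi$ and constant term
$\pi$ times a unit. Over a dense open subset $S^\circ$ of the generic fibre
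mapping into $B^\circ$, our torsor is induced from a $\Delta_0$-torsor with
equation $q=0$. At a point of $S(\cO^\nr)\cap S^\circ(K^\nr)$, the
polynomial $q$ specializes to an Eisenstein polynomial. The fibre of the
$\Delta_0$-torsor is then connected, so $I$ maps onto $\Delta_0$. Such
points are dense in $S$ by Hensel's lemma, and $S\to B$ is dominant.
\end{proof}

\subsubsection{Types and weights}

A lift of Frobenius in $\Gamma$ makes $\Psi F$ a complex on $\cX_k$. Purity
of $\Psi F$ is understood for this structure, in the sense of
\cite[6.2]{Del}.

\begin{prop}\label{arbitrary}
Let $F$ be a constructible $\Q_\ell$-complex on $X$.
\begin{enumerate}
\item If the type $\tau$ does not occur in $\Psi F$, there is a general
$\beta\in B(\cO^\nr)$ such that $\tau$ occurs in none of the $H^i(Z_J,F)$.
\item If $\Psi F$ is pure of weight $0$, there is a general $\beta\in
B(\cO^\nr)$ such that each $H^i(Z_J,F)^I$ is pure of weight $i$.
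\end{enumerate}
\end{prop}

\begin{proof}
Let $B^\circ\subset B_K$ be a dense open subset on which all the $\cR^i_J$
are lisse. Let $\cR$ be any lisse $\ell$-adic sheaf on $B^\circ_{K^\nr}$,
viewed as a $\Q_\ell$-representation with a stable lattice $\Lambda$. For
a group $H$ acting through the monodromy group, $(\cR/\Lambda)^H$ is the
sum of a finite group and of $\dim\cR^H$ copies of $\Q_\ell/\Z_\ell$.
Hence
\[
\dim\cR^H\leq\dim_{\mathbb F_\ell}\ell^{n-1}\bigl((\Lambda/\ell^n)^H\bigr),
\]
with equality for $n$ large. Choose $n$ giving equality for $H=\widetilde
I$, and apply Lemma \ref{hilbert} to the torsor of bases of
$\Lambda/\ell^n$. We find a dense set of $\beta$, with reduction in any
prescribed $B'$, such that
\begin{equation}\label{inequality}
\dim\cR_\beta^{I}\leq\dim\cR_{\overline\Omega}^{\widetilde I}.
\end{equation}
Finitely many sheaves can be treated at once by taking the product of the
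torsors. A dense set of rational points remains dense in $B_{\mathbb C}$,
so we can take $\beta$ general.

In case (1), Lemma \ref{gauss} shows that $\cR=\cR^i_J\otimes\tau^\vee$
has no $\widetilde I$-invariants. We conclude by \eqref{inequality}.

In case (2), take $\cR=\cR^i_J$. Let $\mathcal K$ be the restriction to
$B_k$ of the underived direct image of $\cR$ under $B^\circ\to B$. Its
stalk at $\bar\eta$ is $\cR_{\overline\Omega}^{\widetilde I}$. By Lemma
\ref{gauss}, on a dense open subset $B'$ of $B_k$, it is a lisse subsheaf
of $R^ih_*\Psi F$. The complex $Rh_*\Psi F$ is pure of weight $0$
\cite[6.2.6]{Del}. After shrinking $B'$, the sheaf $\mathcal K|_{B'}$ is
therefore pointwise pure of weight $i$.

Choose $\beta$ satisfying \eqref{inequality}, with reduction $\bar\beta$ in
$B'$. The stalk $\mathcal K_{\bar\beta}$ consists of the sections of $\cR$
over the inverse image of $B^\circ$ in the strict henselization of $B$ at
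$\bar\beta$. That scheme is connected. So evaluation at $\beta$ is a
Frobenius equivariant injection $\mathcal K_{\bar\beta}\to\cR_\beta^I$. It
is bijective by \eqref{inequality}.
\end{proof}

\subsection{The case where there is a local model}

In this paragraph we assume Properties \ref{h1}, \ref{h2} and \ref{h3},
and work over $\cO^\nr$.

\begin{lemm}\label{charts}
Let $\xi$ be a point of $\cX_{\bar k}$, closed or not. There are a torus
embedding $T\subset\overline T$, smooth morphisms $e:\cW\to\cX$ and
$g:\cW\to\overline T\times M$ with $e^{-1}(\cU)=g^{-1}(T\times M)$, and a
point $\omega\in\cW$ above $\xi$, such that $\kappa(\omega)/\kappa(\xi)$
is separable and $g(\omega)$ is closed.
\end{lemm}

\begin{proof}
If $\xi\in\cU$, take $T$ trivial and $\cW=\widetilde\cU$. Lift $\xi$ to a
point of $\widetilde\cU$ over the separable closure of $\kappa(\xi)$. Its
image in $M$ lies in the orbit of a closed point. The orbit map is smooth,
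so we can translate the lift until its image is that closed point.

In general the question is étale local, so we may assume that $\cX$ is
étale over $\overline T\times\cC$. Let $c\in\cC$ be the image of $\xi$. A
generic point of the fibre of $\cX$ above $c$ lies in $\cU$, and its
residue field is separable over $\kappa(c)$. Apply the first case to this
point, and note that $\cU\to\cC$ is smooth. We get smooth morphisms
$\cW_0\to\cC$ and $g_0:\cW_0\to M$, and a point $\omega_0$ separable over
$c$ with $g_0(\omega_0)$ closed. Put
\[
\cW=T\times(\cX\times_\cC\cW_0),\qquad
e(t,x,w)=x,\qquad g(t,x,w)=(t\bar x,\,g_0(w)),
\]
where $\bar x$ is the image of $x$ in $\overline T$. Both maps are smooth.

Let $\omega_1$ be a generic point of
$\Spec(\kappa(\xi)\otimes_{\kappa(c)}\kappa(\omega_0))$. It is separable
over $\xi$. Its image in $\overline T$ lies in an orbit, which is a
quotient of $T$ by a subtorus. So some $t\in T(\kappa(\omega_1))$ moves
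that image to the origin of the orbit. Take $\omega=(t,\omega_1)$.
\end{proof}

\begin{prop}\label{equisingular}
Suppose that $\HH_\ell$ extends to a lisse sheaf on $\cU$. There is a
general $\beta\in B(\cO^\nr)$ such that $I$ acts unipotently on all the
$H^i_c(Z_J\cap U,\HH_\ell)$.
\end{prop}

\begin{proof}
In Lemma \ref{charts}, separability shows that a dense open subset $S$ of
the closure of $\omega$ is smooth over a smooth open subset of the closure
of $\xi$. Moreover $S$ lies in a fibre of $g$. By noetherian induction,
finitely many of the smooth subvarieties $e(S)$ cover $\cX_{\bar k}$. By
Bertini's theorem there is a general $\beta$ such that, for every $J$, the
reductions of the $|J|$ equations of $Z_J$ have independent differentials
on each $e(S)$ at their common zeros. Let $\cX_J\subset\cX$ be defined by
these equations.

Let $x$ be a closed point of $\cX_{J,\bar k}$. Lift it to a closed point
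$w$ of one of the $S$. The equations have independent differentials on $S$
at $w$, hence on the fibre of $g$ through $w$. So
$e^{-1}(\cX_J)\to\overline T\times M$ is smooth at $w$.

Let $\mathcal H$ be the extension by zero of $\HH_\ell$ from $\cU$ to
$\cX$. We claim that its inverse image to $e^{-1}(\cX_J)$ is locally
acyclic over $M$ near $w$. If $\overline T$ is smooth, the boundary is a
divisor with relative normal crossings over $M$. The generic points of $M$
have characteristic $0$, so $\HH_\ell$ is tame along the boundary by
Abhyankar's lemma \cite[XIII, 2.3 and 5.5]{SGA1}. The claim is then
\cite[Appendice, 1.3.3]{Fin}. In general, pull back to a toric resolution
of $\overline T$, and use that proper direct images preserve local
acyclicity.

Let $m$ be the image of $w$ in $M$. Smooth base change along $e$ and local
acyclicity \cite[Appendice, 2.10]{Fin} give an $I$-equivariant isomorphism
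\[
\Psi(\mathcal H|_{\cX_J})_x\simeq\mathcal H_x\otimes(\Psi\Q_\ell)_m .
\]
The action of $I$ on the right is unipotent by Property \ref{h3}. We
conclude by proper base change for $\cX_J$.
\end{proof}

\section{Comparison theorems}\label{comparison}

We keep the situation of paragraph \ref{situation}. The first two theorems
hold for every $p$ and every projective model $\cX$.

\begin{theo}\label{types}
Let $W$ be a semistable representation of $\Gamma$, and let $F$ be a
perverse subquotient of $W\otimes j_!\HH_p[d]$. Each $H^n(X,F)$ is de
Rham, and every type occurring in it occurs in $\Psi(j_!\HH_\ell)$.

In particular, if $X$ is smooth, every type occurring in $H^i(X,\Q_p)$
occurs in $\Psi\Q_\ell$. If $I$ acts unipotently on the stalks of
$\Psi\Q_\ell$, then $H^i(X,\Q_p)$ is semistable for all $i$.
\end{theo}

\begin{theo}\label{cris}
Suppose that $X$ is smooth and that $\Psi\Q_\ell$ is pure of weight $0$.
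For every $i$, the representation $H^i(X,\Q_p)$ is potentially
crystalline, and the Weil group has the same character on
$\WD(H^i(X,\Q_p))$ as on $\WD(H^i(X,\Q_\ell))$.

The purity hypothesis holds if $\Q_\ell\to\Psi\Q_\ell$ is an isomorphism.
In that case $H^i(X,\Q_p)$ is crystalline, and
$\varphi^{[k:\mathbb F_p]}$ has the same characteristic polynomial on
$D_{\mathrm{cris}}(H^i(X,\Q_p))$ as the geometric Frobenius on
$H^i(\cX_{\bar k},\Q_\ell)$.
\end{theo}

\begin{theo}\label{torsion}
Assume Properties \ref{h1}, \ref{h2} and \ref{h3}, and that $\HH_\ell$
extends to a lisse sheaf on $\cU$. Let $\VV$ be attainable with
Hodge--Tate weights in $[r,s]$, and let $\Lambda'\subset\Lambda$ be
lattices in $\VV$. For every $i$, the $\Gamma$-modules
$H^i_c(U,\Lambda/\Lambda')$ and $H^i(U,\Lambda/\Lambda')$ are torsion
semistable with weights in
\[
[\,r+\max(0,i-d),\ s+\min(i,d)\,].
\]
\end{theo}

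\begin{theo}\label{shimura}
Let $p>2$, and let $\Sh_{\mathsf K}$ be a Shimura variety of abelian type
and dimension $d$, with $\mathsf K_p$ parahoric and $\mathsf K^p$
sufficiently small. Let $K/E_v$ be a finite extension such that $G^\ad$
splits over $K^\nr$. Let $V$ be an algebraic representation of $G^c$ over
$\Q_p$, and suppose that the Hodge--Tate weights of $\FF(V)$ lie in
$[r,s]$. For every $i$:
\begin{enumerate}
\item for all $\mathsf K_p$-stable lattices $\Lambda'\subset\Lambda$ in
$V$, the $\Gamma$-modules $H^i(\Sh_{\mathsf K},\FF(\Lambda/\Lambda'))$ and
$H^i_c(\Sh_{\mathsf K},\FF(\Lambda/\Lambda'))$ are torsion semistable with
weights in $[r+\max(0,i-d),\,s+\min(i,d)]$;
\item the representations $H^i(\Sh_{\mathsf K},\FF(V))$ and
$H^i_c(\Sh_{\mathsf K},\FF(V))$ are semistable, and so is the intersection
cohomology of the minimal compactification with coefficients in $\FF(V)$.
\end{enumerate}
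\end{theo}

The passage from $\ell$ to $p$ is made in the following lemma.

\begin{lemm}\label{key}
Let $\beta$ be general, and let $F$ be as in Theorem \ref{types}. The
$C^{a,b}(F)$ are de Rham. A type which occurs in none of the
$H^i_c(Z_J\cap U,\HH_\ell)$ occurs in none of the $C^{a,b}(F)$, hence in
none of the $H^n(X,F)$.
\end{lemm}

\begin{proof}
Put $C_\lambda=C^{a,b}(j_!\HH_\lambda[d])$. By Lemma \ref{derham}, $C_p$ is
de Rham. By Proposition \ref{cells}(3) and Lemma \ref{euler}, the Weil
group has the same character on $\WD(C_p)$ as on $\WD(C_\ell)$. The same
formula shows that the given type has multiplicity zero in $C_\ell$. So it
does not occur in $C_p$. By exactness, $C^{a,b}(F)$ is a subquotient of
$W\otimes C_p$, and $I$ acts trivially on $\WD(W)$. The last assertion
follows from Proposition \ref{cells}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{types}]
Lemma \ref{key}, for any general $\beta$, shows that $H^n(X,F)$ is a
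subquotient of a de Rham representation. Let $\tau$ be a type which does
not occur in $\Psi(j_!\HH_\ell)$. Choose $\beta$ by Proposition
\ref{arbitrary}(1), applied to $j_!\HH_\ell$. By Lemma \ref{key}, $\tau$
does not occur in $H^n(X,F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cris}]
We first show that $\WD(H^i(X,\Q_p))$ is pure of weight $i$. For this we
may enlarge $K$, and assume that only the trivial type occurs in
$\Psi\Q_\ell$. By Theorem \ref{types}, the same then holds in
$H^*(X,\Q_\lambda)$ for both values of $\lambda$. The group
$H^i(X,\Q_\ell)$ is pure of weight $i$ by \cite[6.2.6]{Del}.

Choose $\beta$ by Proposition \ref{arbitrary}(2), applied to $\Q_\ell$.
For $0\leq n\leq d$, let $Y_n=X\cap L_1\cap\dots\cap L_{d-n}$. This is a
smooth projective variety of dimension $n$. Let $D_\lambda^n$ be the part
of trivial type in $\WD(H^n(Y_n,\Q_\lambda))$. The kernel of $N$ on
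$D^n_\ell$ is $H^n(Y_n,\Q_\ell)^I$, which is pure of weight $n$. As $N$
lowers weights, all the weights of $D^n_\ell$ are at least $n$. By
Poincaré duality, $D^n_\ell$ is pure of weight $n$.

Suppose that purity is known for $H^i(X,\Q_p)$ when $i<n$. By the weak
Lefschetz theorem and duality, for $i\neq n$ the representation
$H^i(Y_n,\Q_\lambda)$ is of trivial type and pure of weight $i$. Its
dimension does not depend on $\lambda$. Apply Theorem \ref{ochiai} to $Y_n$
and take the part of trivial type. It follows that $D^n_p$ and $D^n_\ell$
have the same number of Frobenius eigenvalues of each weight. So $D^n_p$ is
pure of weight $n$. By the weak Lefschetz theorem it contains
$\WD(H^n(X,\Q_p))$. This proves purity for $i\leq d$ by induction, and
duality gives the other degrees.

Purity forces $N=0$. Over the original field $K$, the terms of the
alternating sum in Theorem \ref{ochiai} for $X$ are now separated by their
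weights. Hence the characters agree in each degree.

Finally, suppose that $\Psi\Q_\ell=\Q_\ell$. This complex has weights
$\leq0$. Since $\Psi$ commutes with duality, its dual is
$\Q_\ell(d)[2d]$, which also has weights $\leq0$. So it is pure. The
$H^i(X,\Q_p)$ are semistable by Theorem \ref{types}, hence crystalline. We
have $H^i(X,\Q_\ell)=H^i(\cX_{\bar k},\Q_\ell)$, which gives the last
assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion}]
Choose $\beta$ by Proposition \ref{equisingular}. For a lisse sheaf
$\Lambda$ on $U$, abbreviate $C^{a,b}(j_!\Lambda[d])$ to
$C^{a,b}(\Lambda)$. By Lemma \ref{key}, every $C^{a,b}(\VV)$ is semistable.

If $Y\subset U$ is a smooth subvariety of dimension $e$, the Hodge--Tate
weights of $H^*_c(Y,\VV)$ lie in $[r,s+e]$. This follows from the filtered
de Rham comparison isomorphism with compact support \cite{LLZ}. By
Proposition \ref{cells}(3), the weights of $C^{a,b}(\VV)$ then lie in
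$[r+a,\,s+d-b]$. If $a-b=i-d$, then $a\geq\max(0,i-d)$ and
$d-b\leq\min(i,d)$. So the weights of $C^{i-d}(\VV)$ lie in the required
interval.

Apply the exact functor $C^n$ to $0\to\Lambda\xrightarrow{p}\Lambda\to
\Lambda/p\to0$. We see that $C^n(\Lambda)$ is torsion-free. It is thus a
lattice in $C^n(\VV)$, as is $C^n(\Lambda')$, and
\[
C^n(\Lambda/\Lambda')=C^n(\Lambda)/C^n(\Lambda').
\]
By Proposition \ref{cells}(2), $H^i_c(U,\Lambda/\Lambda')$ is a subquotient
of this module for $n=i-d$. This proves the assertion for $H^i_c$.

The module $H^i(U,\Lambda/\Lambda')$ is the Pontryagin dual of
$H_c^{2d-i}(U,\Lambda'^\vee/\Lambda^\vee)(d)$. The sheaf $\VV^\vee$ is
attainable with weights in $[-s,-r]$. The first case therefore gives the
interval $[r+d-\min(2d-i,d),\ s+d-\max(0,d-i)]$, which is the stated one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shimura}]
Hecke translation identifies each geometric component with the neutral
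component at a conjugate level, which is again parahoric at $p$. It
respects $\FF(V)$. So it suffices to treat the component $U$ of paragraph
\ref{data}. By that paragraph and Lemma \ref{automorphic}, Theorem
\ref{torsion} applies to $\VV=\FF(V)|_U$. This proves (1).

For (2), choose $\beta$ by Proposition \ref{equisingular}. Apply Lemma
\ref{key} to $j_!\VV[d]$ and to its quotient $j_{!*}\VV[d]$. We find that
$H^*_c(U,\VV)$ and $H^*(X,j_{!*}\VV[d])$ are semistable. Duality gives the
same for $H^*(U,\VV)$.

Finally, apply the decomposition theorem \cite[6.2.5]{BBD} to the map from
$X$ to the minimal compactification. Over $\overline K$ the sheaf $\VV$ is
semisimple of geometric origin. So the perverse Leray spectral sequence of
$j_{!*}\VV[d]$ degenerates, and the intersection complex is the summand
with full support of the perverse direct image of degree $0$. Both the
spectral sequence and this summand are canonical, hence defined over $K$.
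The intersection cohomology is therefore a $\Gamma$-equivariant
subquotient of $H^*(X,j_{!*}\VV[d])$.
\end{proof}

\begin{rema}
Theorem \ref{torsion} needs more hypotheses than Theorem \ref{types}
because in Proposition \ref{arbitrary} the hyperplanes depend on $\tau$.
Other types may appear in the terms $C^{a,b}$. This is harmless for
rational cohomology, where types are excluded one at a time, but it
prevents us from obtaining semistable lattices. Note also that Theorem
\ref{types} does not compare the multiplicity of a type in $H^i(X,\Q_p)$
with its multiplicity in $H^i(X,\Q_\ell)$. We obtain that equality only
under the purity hypothesis of Theorem \ref{cris}. The restriction $p>2$
in Theorem \ref{shimura} comes only from the results on integral models
quoted in paragraph \ref{data} and Lemma \ref{automorphic}.
\end{rema}

\begin{thebibliography}{SGA1}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux
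pervers}, Astérisque 100 (1982).

\bibitem[Be87]{Bei87} A.~Beilinson, \emph{On the derived category of
perverse sheaves}, in Lecture Notes in Math. 1289, Springer, 1987.

\bibitem[Be12]{Bei12} A.~Beilinson, \emph{$p$-adic periods and derived de
Rham cohomology}, J. Amer. Math. Soc. 25 (2012).

\bibitem[Ber]{Ber} L.~Berger, \emph{Représentations $p$-adiques et
équations différentielles}, Invent. Math. 148 (2002).

\bibitem[Bor]{Bor} J.~Borger, \emph{Conductors and the moduli of residual
perfection}, Math. Ann. 329 (2004).

\bibitem[CL]{CL} X.~Caruso, T.~Liu, \emph{Some bounds for ramification of
$p^n$-torsion semi-stable representations}, J. Algebra 325 (2011).

\bibitem[De77]{Fin} P.~Deligne, \emph{Théorèmes de finitude en cohomologie
$\ell$-adique}, with an appendix by L.~Illusie, in SGA $4\frac12$, Lecture
Notes in Math. 569, Springer, 1977.

\bibitem[De80]{Del} P.~Deligne, \emph{La conjecture de Weil II}, Publ.
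Math. IHÉS 52 (1980).

\bibitem[EG]{EG} M.~Emerton, T.~Gee, \emph{$p$-adic Hodge-theoretic
properties of étale cohomology with mod $p$ coefficients, and the
cohomology of Shimura varieties}, Algebra Number Theory 9 (2015).

\bibitem[Fal]{Fal} G.~Faltings, \emph{Crystalline cohomology and $p$-adic
Galois-representations}, in Algebraic analysis, geometry, and number
theory, Johns Hopkins Univ. Press, 1989.

\bibitem[Fon]{Fon} J.-M.~Fontaine, \emph{Représentations $\ell$-adiques
potentiellement semi-stables}, Astérisque 223 (1994).

\bibitem[HN]{HN} T.~Haines, B.~C.~Ngô, \emph{Nearby cycles for local
models of some Shimura varieties}, Compositio Math. 133 (2002).

\bibitem[HR]{HR} T.~Haines, T.~Richarz, \emph{The test function conjecture
for parahoric local models}, J. Amer. Math. Soc. 34 (2021).

\bibitem[HPR]{HPR} X.~He, G.~Pappas, M.~Rapoport, \emph{Good and
semi-stable reductions of Shimura varieties}, J. Éc. polytech. Math. 7
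(2020).

\bibitem[KP]{KP} M.~Kisin, G.~Pappas, \emph{Integral models of Shimura
varieties with parahoric level structure}, Publ. Math. IHÉS 128 (2018).

\bibitem[KPZ]{KPZ} M.~Kisin, G.~Pappas, R.~Zhou, \emph{Integral models of
Shimura varieties with parahoric level structure, II}, arXiv:2409.03689.

\bibitem[LLZ]{LLZ} K.-W.~Lan, R.~Liu, X.~Zhu, \emph{De Rham comparison and
Poincaré duality for rigid varieties}, Peking Math. J. 6 (2023).

\bibitem[LSt]{LS} K.-W.~Lan, B.~Stroh, \emph{Nearby cycles of automorphic
étale sheaves}, Compos. Math. 154 (2018).

\bibitem[LSu]{LSuh} K.-W.~Lan, J.~Suh, \emph{Vanishing theorems for
torsion automorphic sheaves on general PEL-type Shimura varieties}, Adv.
Math. 242 (2013).

\bibitem[Lev]{Lev} B.~Levin, \emph{Local models for Weil-restricted
groups}, Compos. Math. 152 (2016).

\bibitem[Lov]{Lov} T.~Lovering, \emph{Integral canonical models for
automorphic vector bundles of abelian type}, Algebra Number Theory 11
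(2017).

\bibitem[Mad]{Mad} K.~Madapusi Pera, \emph{Toroidal compactifications of
integral models of Shimura varieties of Hodge type}, Ann. Sci. Éc. Norm.
Supér. 52 (2019).

\bibitem[Nor]{Nor} M.~Nori, \emph{Constructible sheaves}, in Algebra,
arithmetic and geometry (Mumbai, 2000), Tata Inst. Fund. Res., 2002.

\bibitem[Och]{Och} T.~Ochiai, \emph{$l$-independence of the trace of
monodromy}, Math. Ann. 315 (1999).

\bibitem[PZ]{PZ} G.~Pappas, X.~Zhu, \emph{Local models of Shimura
varieties and a conjecture of Kottwitz}, Invent. Math. 194 (2013).

\bibitem[Ric]{Ric} T.~Richarz, \emph{Spaces with $\mathbb G_m$-action,
hyperbolic localization and nearby cycles}, J. Algebraic Geom. 28 (2019).

\bibitem[Roz]{Roz} S.~Rozensztajn, \emph{Comparaison entre cohomologie
cristalline et cohomologie étale $p$-adique sur certaines variétés de
Shimura}, Bull. Soc. Math. France 137 (2009).

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Revêtements étales et groupe
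fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Tsu]{Tsu} T.~Tsuji, \emph{$p$-adic étale cohomology and
crystalline cohomology in the semi-stable reduction case}, Invent. Math.
137 (1999).

\bibitem[Wu]{Wu} P.~Wu, \emph{Arithmetic compactifications of integral
models of Shimura varieties of abelian type}, arXiv:2505.09135.

\bibitem[YZZ]{YZZ} J.~Yang, I.~Zachos, Z.~Zhao, \emph{On semi-stable
integral models for Shimura varieties}, arXiv:2608.07105.

\end{thebibliography}

\end{document}
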